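\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{cor}[pro]{Corollary}
\newtheorem{lem}[pro]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[pro]{Definition}
\newtheorem{rems}[pro]{Remarks and examples}
\newtheorem{ste}{Step}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\bou}{\mathbf{B}}
\newcommand{\cc}{\mathscr{C}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\cost}{\mathbf{c}}
\newcommand{\poi}{\mathbf{P}}
\newcommand{\rest}{\,\llcorner\,}

\title{$L^p$ Hodge theory for complete subanalytic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$L^2$ harmonic forms, reduced $L^p$ cohomology, real algebraic manifolds, subanalytic sets, Poincar\'e inequality, isoperimetric inequality.}
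\subjclass[2020]{58A14, 32B20, 14P10, 58A12, 49Q15}

\begin{document}

\begin{abstract}
Given a closed, possibly unbounded, globally subanalytic submanifold of $\R^n$, we prove that its reduced $L^p$ cohomology is finite dimensional in all degrees, for all $p\in(1,\infty)$, and for all positive continuous globally subanalytic weights. No assumption is made on the curvature or on the shape of the ends. In particular, the $L^2$ harmonic forms of an oriented nonsingular real algebraic set form a finite dimensional space, whose dimension is bounded in terms of $n$ and of the degree. The main difficulty is to establish a Poincar\'e inequality for differential forms on large annuli, valid on a subspace of bounded codimension. We derive it from a weighted isoperimetric inequality for chains.
\end{abstract}
\maketitle

\section{Introduction}

On a compact Riemannian manifold, harmonic forms make up a finite dimensional space. On a complete noncompact manifold, the $L^2$ harmonic forms still represent a cohomology, the reduced $L^2$ cohomology, but finiteness is lost, as the hyperbolic plane shows. J.~Lott proved that finiteness only depends on the geometry at infinity \cite{lott}, and to decide which geometries guarantee it is a basic problem of the subject \cite[Section 1.3]{carnotes}. It holds for cylindrical ends \cite{aps}, flat ends \cite{carflat}, fibred boundary and fibred cusp ends \cite{hhm}, Euclidean submanifolds of finite total curvature \cite{carsob}, and quasi-fibred boundary metrics that satisfy some vanishing conditions \cite{kr}. These results start from a model for the metric at infinity or from a control on the curvature. A nonsingular real algebraic subset of $\R^n$, or even the graph of a polynomial mapping, comes with neither. Its curvature may be unbounded, and its intersections with large spheres may collapse at many different rates onto a very singular set.

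For {\it bounded} singular sets, Hodge theory was initiated by J.~Cheeger in the metrically conical case \cite{cheeger}. M.~Gromov studied the spectrum of semialgebraic sets in terms of their degree \cite{gromov}. G.~Valette \cite{source} showed that the Lipschitz geometry of subanalytic sets can take the place of a model metric: he obtained finiteness, duality, and a Hodge theorem for $L^p$ forms on all bounded subanalytic manifolds, when $p$ is large or close to $1$.

In this article we treat the {\it complete} manifolds, for {\it all} $p\in(1,\infty)$, including $p=2$. We show that every closed globally subanalytic submanifold of $\R^n$ has finite dimensional reduced $L^p$ cohomology (Theorem \ref{thm_main}), with a bound which is uniform in families. The Hodge theorem and Poincar\'e duality then take the same form as on a compact manifold (Corollary \ref{cor_hodge}), and we get a bound of Thom--Milnor type for $L^2$ harmonic forms (Corollary \ref{cor_alg}). We do not give a formula for the dimension, which is not a topological invariant of the manifold (see \ref{rems}).

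The theorem will follow from a Poincar\'e inequality on the annulus of radius $R$, with constant $R(\log R)^\delta$, valid under a number of linear conditions that is independent of $R$ (Theorem \ref{thm_annuli}). After rescaling and thickening the annulus, this becomes a statement about weights on $\R^n$, which we prove in two stages. In section \ref{sect_iso} we show that every cycle is homologous, at a small cost, to a combination of boundedly many fixed cycles. By duality, this gives the Poincar\'e inequality with the loss of a large power of $\log R$. That loss is harmless at scales below a negative power of $\log R$. The remaining scales can be grouped into boundedly many ranges, on each of which an induction on $n$ applies. This makes the exponent arbitrarily small (section \ref{sect_poincare}).

Several ingredients are borrowed. The grids of section \ref{sect_grids} are built by Valette's method for Lipschitz triangulations \cite{vlt,vreg}. The nearest precedents of section \ref{sect_iso} are the linear isoperimetric inequality of De Pauw and Hardt in a fixed compact subanalytic set \cite{dph} and Valette's vanishing homology \cite{vvan}. We bound a velocity by the length of a definable curve, as in the talweg argument of \cite{dk}. Poincar\'e inequalities on subspaces of finite codimension were used to count harmonic functions in \cite{cm,kleiner}.

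\subsection{Some notations and conventions}
The letter $M$ denotes an oriented $m$-dimensional $\cc^\infty$ submanifold of $\R^n$, without boundary, which is a {\it closed globally subanalytic} subset of $\R^n$. It carries the induced metric, which is complete.

$\bou(x,r)$: open ball; $\bou_r:=\bou(0,r)$.

$D^r$: open $r$-neighborhood of a set $D$.

$x_{<i}:=(x_1,\dots,x_{i-1})$, for $x\in\R^n$.

$\|\omega\|_U:=(\int_U w^p|\omega|^p)^{1/p}$, where $w$ is the weight under consideration. The exponent $p\in(1,\infty)$ is fixed, and $p'=p/(p-1)$.

$d$: exterior differential in the sense of currents. Forms of degree $-1$ are zero, so that a $0$-form has a primitive on a set if and only if it vanishes there.

$\mass_\mu(Z):=\int\mu\,d\|Z\|$: mass of a current $Z$ with density $\mu$.

\section{Definitions and main results}

\subsection{Reduced $L^p$ cohomology}
For globally subanalytic sets and functions, we refer to \cite{livre}. All semialgebraic ones are such. Let $w:\R^n\to(0,\infty)$ be continuous and globally subanalytic. We write $Z^k_p(M,w)$ for the space of closed $k$-forms with $\|\omega\|_M<\infty$, and $\overline E{}^k_p(M,w)$ for the closure in this space of the differentials of smooth compactly supported forms. The {\bf reduced $L^p$ cohomology} is
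$$\overline H{}^k_p(M,w):=Z^k_p(M,w)/\overline E{}^k_p(M,w).$$
Since $M$ is complete, this is the usual definition when $w=1$, and $\overline H{}^k_2(M,1)$ is isomorphic to the space of $L^2$ solutions of $\Delta\omega=0$ in degree $k$ \cite[Section 1.1]{carnotes}.

\subsection{The main theorems}

\begin{thm}\label{thm_main}(Finiteness)
For all $k$ and all $p\in(1,\infty)$, the space $\overline H{}^k_p(M,w)$ is finite dimensional. For fixed $p$, its dimension remains bounded when $(M,w)$ ranges over a globally subanalytic family.
\end{thm}

Following \cite{source}, we call {\bf $p$-harmonic} the elements of
$$\mathscr H^k_p(M,w):=\{\omega\in Z^k_p(M,w):\ d(w^p|\omega|^{p-2}*\omega)=0\}.$$

\begin{cor}\label{cor_hodge}($L^p$ Hodge theorem and duality)
Each class of $\overline H{}^k_p(M,w)$ has exactly one $p$-harmonic representative, and $\mathscr H^k_p(M,w)$ is homeomorphic to a finite dimensional vector space. The pairing $\int_M\alpha\wedge\beta$ between $\overline H{}^k_p(M,w)$ and $\overline H{}^{m-k}_{p'}(M,1/w)$ is perfect.
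\end{cor}
\begin{proof}
By uniform convexity, each class has a unique element of least norm, which depends continuously on the class. By convexity, it is characterized by the Euler--Lagrange equation, which is the equation defining $\mathscr H^k_p(M,w)$. The pairing identifies the dual of $L^p$ with weight $w$ with $L^{p'}$ with weight $1/w$. By definition of $d$, the annihilator of $\overline E{}^k_p(M,w)$ is $Z^{m-k}_{p'}(M,1/w)$. By symmetry and reflexivity, that of $Z^k_p(M,w)$ is $\overline E{}^{m-k}_{p'}(M,1/w)$. Theorem \ref{thm_main} gives the rest.
\end{proof}

The case $p=2$, $w=1$ of Theorem \ref{thm_main} contains:

\begin{cor}\label{cor_alg}
For all $n$ and $D$ there is $N(n,D)$ such that, if $M$ is the zero set of polynomials of degree at most $D$, then its space of $L^2$ harmonic forms has dimension at most $N(n,D)$.
\end{cor}

The estimate behind these results concerns the annuli
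$$A_R:=M\cap\{3R<|x|<4R\}\quad\mbox{and}\quad A'_R:=M\cap\{R<|x|<8R\}.$$

\begin{thm}\label{thm_annuli}(Poincar\'e inequality at infinity)
Let $\delta>0$. There are $N$ and $C$ such that for all large $R$ the space of exact $L^p$ $k$-forms on $A'_R$ has a subspace of codimension at most $N$ carrying a linear mapping $\omega\mapsto\eta$ with
$$d\eta=\omega\ \mbox{ on }A_R,\qquad \|\eta\|_{A_R}\le CR(\log R)^\delta\,\|\omega\|_{A'_R}.$$
The same $N$ works for all members of a globally subanalytic family of pairs $(M,w)$.
\end{thm}

\section{Some material from subanalytic geometry}

\subsection{Tame objects and weights}
As we need real powers, {\bf definable} will refer to the polynomially bounded o-minimal structure generated by globally subanalytic sets and power functions \cite{miller}.

Until the end of section \ref{sect_poincare}, all objects depend on parameters, which we do not display. One of them is a number $\ep\in(0,1/3)$, and we set
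$$T:=\log(1/\ep).$$
A quantity is {\bf bounded} if it is bounded independently of the parameters. The letters $C,c,K,\kappa$, when used as numbers, denote positive constants independent of them. We write $a\lesssim b$ for $a\le Cb$, $a\sim b$ for $a\lesssim b\lesssim a$, and
$$a\lessapprox b\quad\mbox{for}\quad a\le CT^Cb.$$
Lipschitz and bi-Lipschitz constants are bounded unless otherwise stated.

A set or a mapping is {\bf tame} if it stays in one definable family when the parameters vary. Cell decomposition, definable choice, and triangulation can be performed in families \cite{vdd}, so that they turn tame objects into tame objects. In each statement, the constants and families of the conclusion only depend on those of the hypothesis. Points, radii, and chains may be counted among the parameters.

\begin{dfn}
A {\bf weight} is a tame function $w:\R^n\to(0,\infty)$ such that $|\log w|\lesssim T$, and $w(x)\sim w(y)$ whenever $|x-y|\le\ep$.
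\end{dfn}

Weights are stable under products, fixed real powers, tame bi-Lipschitz changes of coordinates, restriction to affine subspaces, and the rescalings $y\mapsto w(x+ry)$, $r\lesssim1$.

We shall use the following two theorems.

\begin{thm}\label{thm_rv}(Regular vectors, \cite[Theorem 2.2]{vreg}, \cite[Chapter 3]{livre})
If $W\subset\R^n$ is tame and has empty interior, there is a tame bi-Lipschitz homeomorphism $\Theta$ of $\R^n$ such that $\Theta^{-1}(W)$ lies in the union of the graphs of boundedly many tame Lipschitz functions $\xi_1\le\dots\le\xi_N$ on $\R^{n-1}$.
\end{thm}

\begin{thm}\label{thm_prep}(Preparation, \cite{vdds})
If $f:\R\to[0,\infty)$ is tame, there are boundedly many points such that on each complementary interval $f(y)\sim a|y-\theta|^\lambda$, where $a\ge0$, $\theta$ is one of the points, and $\lambda$ belongs to a fixed finite set. In a definable family, these data depend definably on $f$.
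\end{thm}

\subsection{Grids}\label{sect_grids}
A {\bf grid} consists, for each $i\le n$, of boundedly many tame Lipschitz functions $\xi_{i,1}\le\dots\le\xi_{i,N_i}$ on $\R^{i-1}$, $N_i\geq 1$. It has a parametrization $h:\R^n\to\R^n$, $\tau\mapsto x$, defined recursively by
$$x_i=X_i(x_{<i},\tau_i),$$
where $X_i(x_{<i},\cdot)$ takes the value $\xi_{i,l}(x_{<i})$ at the integer $l\in[1,N_i]$, is affine between consecutive ones, and has slope $1$ outside $[1,N_i]$. Note that $X_i$ is Lipschitz in $x_{<i}$. Let $\lambda_i(\tau)$ be the right derivative of $X_i$ in $\tau_i$, which is $1$ or the width $\xi_{i,l+1}-\xi_{i,l}$ of a band. Put
$$\langle\tau_i\rangle:=d(\tau_i,\{1,\dots,N_i\}),\qquad d_i(x):=\min_l|x_i-\xi_{i,l}(x_{<i})|=\lambda_i(\tau)\langle\tau_i\rangle.$$
A function $g\ge0$ of $\tau$ is {\bf moderate} if $g(\tau)\sim g(\tau')$ whenever $|\tau_i-\tau_i'|\le\langle\tau_i\rangle/2$ for all $i$.

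\begin{lem}\label{lem_grid}
Given boundedly many tame functions $f:\R^n\to[0,\infty)$, there are a tame bi-Lipschitz homeomorphism $\Theta$ and a grid for which all the $f\circ\Theta\circ h$ and all the $\lambda_i$ are moderate.
\end{lem}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Apply Theorem \ref{thm_prep} to the restrictions of the $f$'s to all lines parallel to a coordinate axis. The resulting points form a tame set $W$ with empty interior. Changing one coordinate at a time, we see that $f(x)\sim f(y)$ if $|x-y|\le d(x,W)/2$. Change coordinates by Theorem \ref{thm_rv}. As the $\xi_l$ are Lipschitz, the distance to $W$ is then $\gtrsim d_n$.

Parametrize each vertical segment of a band by $y\in(0,\infty)$, taking $y=s/(1-s)$ at the point $(1-s)\xi_l+s\xi_{l+1}$, and $y=d_n$ in the two unbounded bands. Each $f$ gives, on each band, a function $g(z,y)$, $z\in\R^{n-1}$. By the above,
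\begin{equation}\label{eq_doubling}
g(z,y)\sim g(z,y')\quad\mbox{if } y\sim y'.
\end{equation}
Apply Theorem \ref{thm_prep} to $g(z,\cdot)$. Let $\zeta_1(z)\le\dots\le\zeta_q(z)$ list the number $1$ and the absolute values of the nonzero points obtained, with repetitions so that $q$ is fixed. Set $\zeta_0=0$, $\zeta_{q+1}=\infty$. On $(2\zeta_l,\zeta_{l+1}/2)$ we have $|y-\theta|\sim y$ or $|y-\theta|\sim|\theta|$. Together with (\ref{eq_doubling}), this gives
$$g(z,y)\sim a_l(z)\,y^{\alpha_l(z)}\quad\mbox{for }\zeta_l(z)\le y\le\zeta_{l+1}(z),$$
with $a_l$ and $\alpha_l$ tame and $\alpha_l$ valued in a fixed finite set. Consequently $g(z,y)\sim g(z',y')$ as soon as $y\sim y'$ and, for all $l$, $\zeta_l(z)\sim\zeta_l(z')$, $a_l(z)\sim a_l(z')$, and $\alpha_l(z)=\alpha_l(z')$.

Now apply the induction hypothesis to the $\zeta_l$, the $a_l$, the characteristic functions of the level sets of the $\alpha_l$, the widths $\xi_{l+1}-\xi_l$, and the functions $f(z,\xi_l(z))$. If $\Theta'$ is the resulting homeomorphism, it suffices to change coordinates by $\Theta'\times Id$ and to set $\xi_{n,l}:=\xi_l\circ\Theta'$.
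\end{proof}

\begin{pro}\label{pro_adapted}
Let $w$ be a weight. After a tame bi-Lipschitz change of coordinates fixing $0$, there is a grid such that $w\circ h$ and the $\lambda_i$ are moderate, and $\lambda_i\ge\ep$ for all $i$.
\end{pro}
\begin{proof}
Apply Lemma \ref{lem_grid}, translate, and replace $\xi_{i,l}$ with $\xi_{i,l}+l\ep$. This changes $h$ by $O(\ep)$, hence $w\circ h$ by a bounded factor. The new $\lambda_i$ is at least $\ep$ and differs from the old one by $O(\ep)$. It is thus equivalent to the old one plus $\ep$.
\end{proof}

Such a grid is said to be {\bf adapted} to $w$. Its parametrization $h$ is a homeomorphism. Its {\bf vertices} are the boundedly many points at which all the $d_i$ vanish. Its {\bf edge lengths} are the numbers $(\xi_{i,l+1}-\xi_{i,l})(v_{<i})$, where $v$ is a vertex. We set
$$\ell_i:=\min(1,\ep+d_i),\qquad \rho:=\max_i\ell_i,\qquad J:=\ell_1\cdots\ell_n.$$
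These functions are Lipschitz, and are weights. If $F$ is the set of vertices, rounding the $\tau_i$ one after the other shows that $d(x,F)\lesssim\max d_i(x)$. The converse holds since the $d_i$ are Lipschitz. Hence
\begin{equation}\label{eq_rho}
\rho\sim\min(1,\ep+d(\cdot,F)).
\end{equation}
In particular, $\{\rho<K\sigma\}\cap\bou_K$ is covered by boundedly many balls of radius $\sigma$. For a tame curve $\Gamma\subset\bou_K$, we have
\begin{equation}\label{eq_logs}
\int_\Gamma\rho^{-1}\lesssim T,\qquad\mbox{and}\qquad\int_{\bou_K}J^{-1}\lesssim T^n.
\end{equation}
The first estimate follows from (\ref{eq_rho}), because $\Gamma$ has length $\lesssim r$ in each ball of radius $r$ by Crofton's formula. For the second, integrate successively in $x_n,\dots,x_1$.

\section{Local homotopy operators}\label{sect_local}

We fix in this section a weight $w$ and an adapted grid.

\subsection{Moves and product charts}
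An {\bf $i$-move} replaces a point $x$ with a point $x'$ that has the same $\tau_j$ for all $j\ne i$ and satisfies $|x_i-x'_i|\le\ell_i(x)/2$. Since the $X_j$ are Lipschitz in $x_{<j}$, we then have $|x-x'|\lesssim|x_i-x_i'|$. Moreover,
\begin{equation}\label{eq_move}
\mbox{\it an $i$-move changes $w$, all the $\ell_j$, and the $\lambda_j$ with $j>i$, by bounded factors.}
\end{equation}
Indeed, if $d_i(x)\ge2\ep$ then $|\tau_i-\tau_i'|\le\frac34\langle\tau_i\rangle$, and we apply moderateness twice. Otherwise $|x-x'|\lesssim\ep$. In this case we use that $w$ is a weight, and that the $\ell_j$ and the widths are Lipschitz and at least $\ep$.

Let $\phi$ be a $\Lambda$-Lipschitz mapping of a subset of $\R^i$ that only changes the last coordinate. Its {\bf lift} $\tilde\phi$ is the mapping that acts on $(x_1,\dots,x_i)$ as $\phi$ and preserves the $\tau_j$, $j>i$. If $\tilde\phi(x)$ is always obtained from $x$ by at most $L$ $i$-moves, then
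\begin{equation}\label{eq_lift}
|\tilde\phi(x)-\tilde\phi(x')|\lesssim(\Lambda+C^L)|x-x'|.
\end{equation}
To see this, write $y=\tilde\phi(x)$, $y'=\tilde\phi(x')$. By (\ref{eq_move}), we have for $j>i$
$$|y_j-y_j'|\le C^L|X_j(x_{<j},\tau_j)-X_j(x_{<j},\tau_j')|+C|y_{<j}-y'_{<j}|.$$
The first term is $\lesssim C^L|x-x'|$, so that (\ref{eq_lift}) follows by induction on $j$.

\begin{lem}\label{lem_chart}
There are constants $c,c'$ with the following property. Each $x$ lies in an affine hyperplane $P$ for which there is a tame bi-Lipschitz embedding
$$\Psi:\big(P\cap\bou(x,c\rho(x))\big)\times(-c\rho(x),c\rho(x))\to\R^n$$
such that $\Psi(y,0)=y$, $w(\Psi(y,s))\sim w(y)$, and the image of $\Psi$ contains $\bou(x,c'\rho(x))$.
\end{lem}
\begin{proof}
Choose $i$ with $\ell_i(x)=\rho(x)$ and let $P:=\{y_i=x_i\}$. Let $\Psi(\cdot,s)$ be the lift of the translation of the $i$-th coordinate by $s$. The inverse of $\Psi$ is $z\mapsto(\pi(z),z_i-x_i)$, where $\pi$ is the lift of the mapping that sets this coordinate to $x_i$. As $\ell_i$ is Lipschitz, these mappings are $i$-moves if $c$ and $c'$ are small. We conclude by (\ref{eq_move}) and (\ref{eq_lift}).
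\end{proof}

\subsection{The smoothing operator}
Let $(\phi_t)_{0\le t\le1}$ be an isotopy with $\phi_0=Id$. Assume that the $\phi_t$ are $\Lambda$-bi-Lipschitz, that $t\mapsto\phi_t(x)$ is $\Lambda$-Lipschitz, and that $w\le\Lambda\, w\circ\phi_t$. For a closed $L^p$ form $\omega$, the usual homotopy formula reads
\begin{equation}\label{eq_homotopy}
\omega=\phi_1^*\omega+d\mathcal K\omega,\qquad \mathcal K\omega:=-\int_0^1\iota_{\pa_t}\phi^*\omega\,dt.
\end{equation}
By Minkowski's inequality and a change of variables, $\|\phi_1^*\omega\|_U+\|\mathcal K\omega\|_U\lesssim\Lambda^C\|\omega\|_V$ whenever $V$ contains all the $\phi_t(U)$.

\begin{lem}\label{lem_smooth}
There is a linear operator $\mathcal S$, commuting with $d$ and with values in smooth forms, such that:
\begin{enumerate}[(i)]
\item For fixed $a,b\in\R$ and $q\in(1,\infty)$, we have, with $v:=w^aJ^b$,
$$|\mathcal S\omega(x)|\lesssim v(x)^{-1}J(x)^{-1/q}\,\|v\omega\|_{L^q(\bou(x,C))}.$$
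\item For closed $\omega$, we have $\omega=\mathcal S\omega+d\mathcal K\omega$, where $\mathcal K$ is linear and $\|\mathcal S\omega\|_{\bou_r}+\|\mathcal K\omega\|_{\bou_r}\lesssim\|\omega\|_{\bou_{r+C}}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\phi^i_s$ be the lift of the flow of the Lipschitz vector field $\ell_i\,\pa/\pa x_i$ of $\R^i$. For $|s|\le1/4$ it is an $i$-move, and it is bi-Lipschitz by (\ref{eq_lift}). Set $\Phi_s:=\phi^n_{s_n}\circ\dots\circ\phi^1_{s_1}$ for $s\in[0,1/4]^n$. Define $\mathcal S\omega$ by averaging $\Phi_s^*\omega$ over $s$ and then mollifying at scale $\ep$. Assertion (ii) follows from (\ref{eq_homotopy}), since mollifying is averaging over translations of length at most $\ep$.

The $i$-th coordinate of $\Phi_s(x)$ only depends on $s_1,\dots,s_i$, and its derivative in $s_i$ is $\sim\ell_i(x)$ by (\ref{eq_move}). Thus $s\mapsto\Phi_s(x)$ is injective, with jacobian $\sim J(x)$. As $v(\Phi_s(x))\sim v(x)$, H\"older's inequality gives (i) before mollifying. The estimate survives mollification because $vJ^{1/q}$ is a weight.
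\end{proof}

\subsection{Pushing away from the vertices}
Given a constant $K_0$, we say that a pair $(a,b)$ is {\bf free} if $K_0\ep\le a<b\le1/K_0$ and no edge length belongs to the interval $(a/K_0,K_0b)$.

\begin{lem}\label{lem_push}
If $K_0$ is large enough, then for every free pair $(a,b)$ there is an isotopy as in (\ref{eq_homotopy}), with $\Lambda\lesssim(b/a)^C$, which displaces points by $\lesssim b$ and satisfies $\rho\circ\phi_1\sim b$ on $\{a<\rho<b\}$.
\end{lem}
\begin{proof}
On $\R^i$, take the vector field parallel to $\pa/\pa x_i$ that points away from the nearest graph and has length
$$\min\big(d_i,\ (2b-d_i)_+,\ \lambda_i/2-d_i\big).$$
The last term is omitted in the unbounded bands. This field is Lipschitz on each half of a band and vanishes on its boundary, so that it is Lipschitz. Its length is at most $\ell_i$, and its flow changes $x_i$ by at most $2b$. Run the lifts of these flows for $i=1,\dots,n$ in this order, each for the time $L:=\log(K_0b/a)$. The bound on $\Lambda$ follows from (\ref{eq_move}) and (\ref{eq_lift}). The total displacement is at most $Cb$, with $C$ independent of $K_0$.

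Let $a<\rho(x)<b$, so that $d:=\max d_i(x)\in[a/2,b]$. Fix a small $\kappa$, and let $j$ be the first index such that $d_j(x)\ge\kappa^{n-j}d$. Then $d_i(x)\le\kappa d_j(x)$ for $i<j$. Hence there is a vertex $v$ with $|x_{<j}-v_{<j}|\le C\kappa d_j(x)$.

Suppose that the band of $\R^j$ in which $x$ lies is bounded. Its width at $x_{<j}$ is at least $2d_j(x)$. If $\kappa$ is small and $K_0$ large, its width at $v_{<j}$ is therefore at least $d_j(x)>2a/K_0$. Being an edge length, this width is at least $K_0b$. During the whole isotopy, the first $j-1$ coordinates stay within $Cb$ of $v_{<j}$. For $K_0$ large, the width thus stays above $8b$ and varies by a factor at most $2$.

The first $j-1$ flows preserve $\tau_j$. Whether the band is bounded or not, we thus have $d_j\ge a/K_0$ when the $j$-th flow starts. Along this flow, $\dot d_j=d_j$ as long as $d_j\le b$, and $d_j$ never decreases. Hence $d_j\ge b$ at time $L$, and the later flows do not change $d_j$. This shows $b\le\rho(\phi_1(x))\lesssim b$.
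\end{proof}

\section{An isoperimetric inequality for weights}\label{sect_iso}

\subsection{Chains and their cost}
An {\bf elementary chain} is a current which is the sum of boundedly many oriented tame $\cc^1$ manifolds of the same dimension, lying in a ball of bounded radius. Its ordinary mass is bounded. Elementary chains are stable under boundary, restriction to tame sets, slicing by tame Lipschitz functions, and push-forward by tame continuous mappings of compact sets. The usual Stokes, area, and coarea formulas apply to them (see \cite{hardt}, \cite[Chapter 4]{livre}).

A {\bf chain} is a finite expression $c=\sum a_\alpha Z_\alpha$, with $a_\alpha\in\R$ and $Z_\alpha$ elementary, the index $\alpha$ being counted among the parameters. The number of terms is arbitrary. If it is bounded, $c$ is {\bf short}. Equalities between chains are equalities of currents, and ``$\pa c$ is short'' means that a short expression of $\pa c$ is given. For a weight $\mu$, the {\bf cost} of $c$ is
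$$\cost_\mu(c):=\sum|a_\alpha|\,\big(1+\mass_\mu(Z_\alpha)\big).$$
Operations on chains are performed term by term. If a current is supported in a closed tame set, its terms can be restricted to this set without increasing the cost.

A chain $c$ with short boundary {\bf reduces in} $U$ if $c=e+\pa b$, where $e$ is short, $e$ and $b$ are supported in $U$, and
\begin{equation}\label{eq_reduce}
\cost_\mu(e)+\cost_\mu(b)\lessapprox\cost_\mu(c)+\cost_\mu(\pa c).
\end{equation}

\begin{thm}\label{thm_iso}
Let $\mu$ be a weight on $\R^n$. Every chain supported in $\bou_1$ whose boundary is short reduces in $\bou_{C_0}$. The constant $C_0$ depends on the family and the constants of $\mu$, but not on those of the chain.
\end{thm}

For the rest of this section we fix a grid adapted to $\mu$ and an integer $k\in[0,n]$. We measure a chain $c$ of dimension $j$ by
\begin{equation}\label{eq_bcost}
|c|:=\cost_{\mu\rho^{k-j}}(c).
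\end{equation}

\subsection{Sliding short chains}
We first replace the cost with a definable function.

\begin{lem}\label{lem_proxy}
Let $(z_s)_{s\in S}$ be a tame family of elementary $j$-chains in $\bou_K$. There is a tame function $g\ge1$ on $S$ such that $g(s)\lesssim|z_s|\lessapprox g(s)$.
\end{lem}
\begin{proof}
Project onto the coordinate $j$-planes, and add up the density, with multiplicities, along the finite fibers. This shows that $|z_s|$ is equivalent to $1+\int f_s$, where $f_s\ge0$ is a tame family of functions on a bounded cube of $\R^j$, with $f_s\le\ep^{-C}$. For such a function put
$$f^*(x_{<j}):=\sup_{t>0}\ t\cdot\mbox{length}\{x_j:f(x_{<j},x_j)>t\}.$$
This function is tame, the sets involved being unions of boundedly many intervals. Cutting the range $[1,\ep^{-C}]$ dyadically gives $f^*\le\int f\,dx_j\lesssim1+Tf^*$. It suffices to repeat this for each variable and to add $1$ to the result.
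\end{proof}

\begin{lem}\label{lem_slide}
Let $\mathcal C$ be a collection of short $j$-chains, with common bounds, supported in $\overline\bou_K$. Assume that their boundaries lie in a vector space of bounded dimension. There is a list of boundedly many elementary chains such that every $c\in\mathcal C$ can be written $c=e+\pa b$, where $e$ is a linear combination of the list, $b$ is short, both are supported in $\overline\bou_K$, and $|e|+|b|\lessapprox|c|$.
\end{lem}
\begin{proof}
Assume first that the elements of $\mathcal C$ are cycles. By triangulation and Hardt's triviality theorem, there are finitely many continuous definable mappings $H:S\times\Delta\to\overline\bou_K$, with $\Delta$ a finite simplicial complex and each $H_s$ an embedding, such that every $c=\sum a_\alpha Z_\alpha\in\mathcal C$ is of the form $H_{s*}\zeta$. Here $\zeta$ is a real simplicial cycle whose coefficients are $\lesssim\sum|a_\alpha|$. The simplicial cycles with prescribed signs of coefficients form a rational polyhedral cone. Hence $\zeta$ is a nonnegative combination, without cancellation, of integral cycles taken from a fixed finite set. It therefore suffices to treat the family $z_s:=H_{s*}\zeta$, $s\in S$, for one integral cycle $\zeta$.

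Take a cell decomposition of $\{(g(s),s):s\in S\}$, where $g$ is given by Lemma \ref{lem_proxy}. In each cell, choose a base point whose first coordinate is at most twice its infimum on the cell. Our list consists of the cycles $z_s$ at the base points. In the standard coordinates of a cell, the segment from a given point $(g(s),s)$ to the base point has monotonic first coordinate. It yields a tame path $s(t)$, $t\in[0,1]$, along which $g\le2g(s)$, and thus $|z_{s(t)}|\lessapprox|z_s|$.

Set $G(t,y):=H(s(t),y)$. The elementary chain $b:=-G_*([0,1]\times\zeta)$ satisfies $z_s=z_{s(1)}+\pa b$. Consider the points $y$ of the open $j$-simplices such that $G$ is $\cc^1$ near $(t,y)$ and $G(t,\cdot)$ is an immersion at $y$. At these points, let $\pa_tG^\perp$ be the component of $\pa_tG$ normal to the image of the simplex, and let $V(t)$ be the supremum of $|\pa_tG^\perp|/\rho(G)$. By the area formula and (\ref{eq_bcost}),
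$$|b|\le1+\int_0^1V(t)\,|z_{s(t)}|\,dt.$$
Given $\Lambda>0$, choose definably a point $y(t)$ at which this quotient is at least $\frac12\min(V(t),\Lambda)$, whenever $V(t)>0$. The arc $x(t):=G(t,y(t))$ is tame, uniformly in $\Lambda$. It thus splits into boundedly many $\cc^1$ arcs that are constant or injective. Since $x'(t)-\pa_tG$ is tangent to the image of the simplex, we have $|x'(t)|\ge|\pa_tG^\perp|$. By (\ref{eq_logs}), $\int\min(V,\Lambda)\lesssim T$. Letting $\Lambda\to\infty$, we get $|b|\lessapprox|z_s|$.

In the general case, we may assume $|c|=1$ for all $c\in\mathcal C$. The boundaries then have bounded mass. Choose $c_1,\dots,c_q\in\mathcal C$ whose boundaries form a basis of the span of $\pa\mathcal C$, with determinant at least half of the supremum. By Cramer's rule, $\pa c=\sum t_l\pa c_l$ with $|t_l|\le2$. Apply the first case to the short cycles $c-\sum t_lc_l$, and add the terms of the $c_l$ to the list.
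\end{proof}

\subsection{Proof of Theorem \ref{thm_iso}}
We argue by induction on $n$, the case $n=0$ being trivial. We take for $k$ the dimension of the chain to be reduced, and we work in the coordinates of the grid, in which this chain is supported in some $\bou_K$. In the first two steps, chains may have any dimension, and ``reduces'' refers to (\ref{eq_reduce}) with $|\cdot|$ in place of $\cost_\mu$.

\begin{ste}\label{ste_ball}
There are $c_1$ and $C_1$, only depending on the data of $\mu$, such that if $r\sim\rho(x)$ and $r\le c_1\rho(x)$, then every chain with short boundary supported in $\bou(x,r)$ reduces in $\bou(x,C_1r)$.
\end{ste}
\begin{proof}
Rescale $\bou(x,r)$ to the unit ball. As long as $\rho\sim\rho(x)$, the quantity $|\cdot|$ becomes equivalent in all dimensions to the cost for the weight $y\mapsto\rho(x)^k\mu(x+ry)$. By Lemma \ref{lem_chart}, there is a tame Lipschitz homotopy $G$ from a retraction $\pi$ onto $P$ to the identity, along which this weight changes by a bounded factor. We have
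$$c=\pi_*c+G_*([0,1]\times\pa c)+\pa G_*([0,1]\times c).$$
The second term is short. The first one has short boundary and lies in $P\simeq\R^{n-1}$, so that the induction hypothesis applies to it. That hypothesis determines $C_1$. We then take $c_1$ so small that $\rho\sim\rho(x)$ on $\bou(x,C_1r)$.
\end{proof}

\begin{ste}\label{ste_shell}
Let $K$ and $\kappa$ be constants and $\sigma\le1$. Every chain with short boundary supported in $\bou_K\cap\{\sigma/K<\rho<K\sigma\}$ reduces in the $\kappa\sigma$-neighborhood of the union of the supports of its terms.
\end{ste}
\begin{proof}
We use induction on the dimension of the chain, for all $K$ and $\kappa$. There is nothing to prove in dimension $-1$. We may assume that $\kappa$ is small and $C_1\ge1$. Set $r:=\kappa\sigma/(4C_1)$. Cover the union $Y$ of the supports with boundedly many balls $\bou(x_1,r/2),\dots,\bou(x_q,r/2)$ centered in $Y$.

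For $t\in(r,2r)$ and $B:=\bou(x_1,t)$, consider the slice
$$z:=\pa(c\rest B)-(\pa c)\rest B.$$
Its boundary is the opposite of the slice of $\pa c$, hence short. By the coarea inequality, we can choose $t$ such that $|z|\lesssim|c|$ and $|\pa z|\lesssim|\pa c|$. By induction, $z$ has a reduction $z=e+\pa\beta$ in the $r/(4q)$-neighborhood of $Y\cap\pa B$. Write
$$c=(c\rest B-\beta)+\big(c\rest(\R^n\setminus B)+\beta\big).$$
The boundaries of these two chains are $(\pa c)\rest B+e$ and $(\pa c)\rest(\R^n\setminus B)-e$. They are short, and all the costs involved are $\lessapprox|c|+|\pa c|$. The first chain is supported in $\bou(x_1,3r)$, so that it reduces by step \ref{ste_ball}.

Repeat the operation with the second chain and $x_2$, and so on. A point supporting the last remainder would be within $r/4$ of $Y$, and at distance at least $3r/4$ from all the $x_l$. There is no such point, so that this remainder is zero.
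\end{proof}

\begin{ste}
We prove the theorem.
\end{ste}
\begin{proof}
Let $c$ be a $k$-chain with short boundary. Since $\rho\le1$, we have $|c|+|\pa c|\le\cost_\mu(c)+\cost_\mu(\pa c)=:\Lambda$. Every chain introduced below will satisfy $|\cdot|\lessapprox\Lambda$ and be supported in $\overline\bou_{K+2}$.

Choose $q\lesssim T$ with $2^{1-q}<\ep$. For $0\le l\le q$, choose $t_l\in(2^{-l},2^{1-l})$ and set $U_l:=\{\rho<t_l\}$. Then $U_0=\R^n$ and $U_q=\emptyset$. By the coarea inequality, the $t_l$ can be chosen so that the slices $z_l:=\pa(c\rest U_l)-(\pa c)\rest U_l$ satisfy $|z_l|+|\pa z_l|\lesssim\Lambda$, with $\pa z_l$ short. Step \ref{ste_shell} gives reductions $z_l=e_l+\pa\beta_l$, which we take to be zero for $l=0,q$. Put
$$c_l:=c\rest U_l-\beta_l.$$
Then $c_0=c$, $c_q=0$, and $\pa c_l=(\pa c)\rest U_l+e_l$ is a short cycle. The chain $c_l-c_{l+1}$ is supported where $\rho\sim2^{-l}$. By step \ref{ste_shell} again, $c_l-c_{l+1}=u_l+\pa b_l$ with $u_l$ short.

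We now have $q$ short chains, and it remains to express them by means of a single list. Lemma \ref{lem_slide}, applied to the collection of the cycles $\pa c_l$, gives $\pa c_l=f_l+\pa\gamma_l$, where the $\gamma_l$ are short, $\gamma_q=0$, and the $f_l$ lie in a space of bounded dimension. The short chains $u_l-\gamma_l+\gamma_{l+1}$ have boundaries $f_l-f_{l+1}$, so that the lemma applies to them as well:
$$u_l-\gamma_l+\gamma_{l+1}=e'_l+\pa b'_l,$$
where all the $e_l'$ are combinations of the same bounded list. Summing over $l<q$, we get
$$c=\Big(\gamma_0+\sum e'_l\Big)+\pa\sum(b_l+b'_l).$$
The first chain is short, after collecting terms. Finally, $\cost_\mu\le|\cdot|$ in dimensions $k$ and $k+1$, and $q\lesssim T$. This gives (\ref{eq_reduce}).
\end{proof}

\begin{cor}\label{cor_iso}
Let $\mu$ be a weight, and consider the cycles supported in $\bou_K$ whose terms belong to a given tame family of elementary chains. There is a space $E$ of cycles, of bounded dimension, such that each of them can be written $z=e+\pa b$ with $e\in E$ and $\cost_\mu(b)\lessapprox\cost_\mu(z)$. All these chains are supported in a ball $\bou_C$.
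\end{cor}
\begin{proof}
By Theorem \ref{thm_iso} and a rescaling, $z$ reduces to a short cycle. Apply Lemma \ref{lem_slide} to the collection of all these short cycles, with $k=j=\dim z$.
\end{proof}

\section{Poincar\'e inequalities for weights}\label{sect_poincare}

Let $w$ be a weight and $U\subset V$ open subsets of $\R^n$. We write $\poi(U,V)\lesssim\Lambda$ if, in each degree, the space of closed $L^p$ forms on $V$ has a subspace {\it of bounded codimension} carrying a {\it linear} mapping $\omega\mapsto\eta$ such that
$$d\eta=\omega\ \mbox{ on }U,\qquad\|\eta\|_U\lesssim\Lambda\|\omega\|_V.$$
By linearity, boundedly many such constructions can be performed one after the other on a subspace of bounded codimension. We shall do so without further mention. Note that $\poi$ scales like a length.

\begin{thm}\label{thm_poincare}
Let $w$ be a weight, $D\subset\bou_K$ an open set, and $\kappa$ a constant. For every fixed $\delta>0$, we have $\poi(D,D^\kappa)\lesssim T^\delta$.
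\end{thm}

\subsection{Gluing primitives}

\begin{lem}\label{lem_glue}
Let $\Lambda\ge1$ and $\Omega\subset\R^n$. Assume that $\poi(\bou(x,s),\bou(x,C_0s))\lesssim\Lambda$ for all $x\in\Omega$ and each fixed $s\le s_0$. If $D$ is an open set covered by $N$ unit balls and $D^\kappa\subset\Omega$, then $\poi(D,D^\kappa)\lesssim\Lambda^C$. The exponent $C$ only depends on the constants $n,C_0,s_0,N,\kappa$.
\end{lem}
\begin{proof}
We use induction on the degree, for all $D$ and $\kappa$. Let $s:=\frac12\min(s_0,\kappa/C_0)$. Cover $D$ with boundedly many balls $\bou(x_1,s),\dots,\bou(x_q,s)$, $x_l\in D$. The hypothesis gives primitives $\eta_l$ of $\omega$ on $\bou(x_l,2s)$, which settles the degree $0$.

Suppose that we have a primitive $\eta$ on $U:=\bigcup_{i<l}\bou(x_i,t)$, where $t\le2s$, and let $B:=\bou(x_l,t)$. Define $U'$ and $B'$ in the same way, with radius $t-s/q$. The form $\eta-\eta_l$ is closed on $(U'\cap B')^{s/q}\subset U\cap B$. By induction it equals $d\theta$ on $(U'\cap B')^{s/2q}$. Let $\chi$ be a Lipschitz function supported in the latter set and equal to $1$ on $U'\cap B'$. The forms $\eta$ on $U'$ and $\eta_l+d(\chi\theta)$ on $B'$ glue into a primitive on $U'\cup B'$. Starting from $t=2s$, we reach a primitive on $D$ after $q-1$ steps.
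\end{proof}

\subsection{A first estimate}

\begin{pro}\label{pro_polylog}
For every weight $w$, there is $C$ such that $\poi(\bou_1,\bou_C)\lesssim T^C$.
\end{pro}
\begin{proof}
In degree $0$, closed forms are constant. Let $\omega$ be a closed form of degree $k\ge1$ on a large ball, and let $\|\omega\|$ be its norm on this ball. We work in the coordinates of an adapted grid. Below, the domain is reduced a fixed number of times, always to a ball or cube which is as large as needed if the first radius is a large enough constant.

Set $\mu:=w^{-1}J^{-1/p}$, which is a weight. By Lemma \ref{lem_smooth}, $\alpha:=\mathcal S\omega$ is smooth and closed, and $|\alpha|\lesssim\mu\|\omega\|$. Let $\theta$ be the radial primitive of $\alpha$, which is linear in $\omega$.

Consider a cube $Q$ of bounded size, subdivided by a cubical lattice of mesh $\ep$. For the weight $\mu':=\ep^{-C}\mu$, with $C$ large, all the faces of the lattice have mass at least $1$. Hence $\cost_{\mu'}\le2\mass_{\mu'}$ on lattice chains. Apply Corollary \ref{cor_iso} to $\mu'$ and the lattice $(k-1)$-cycles. Impose on $\omega$ the boundedly many linear conditions $\int_e\theta=0$, $e\in E$. For every lattice cycle $z=e+\pa b$, we then have
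$$\Big|\int_z\theta\Big|=\Big|\int_b\alpha\Big|\lesssim\mass_\mu(b)\|\omega\|\lessapprox\mass_\mu(z)\|\omega\|.$$
By the Hahn--Banach theorem, $z\mapsto\int_z\theta$ extends to a lattice cochain $a$ with the same bound. Its coboundary is the cochain $I\alpha$ given by integration of $\alpha$.

Let $W$ be the cubical Whitney mapping from cochains to forms, which commutes with the differentials. In one variable, $WI$ interpolates functions and averages $1$-forms. It is homotopic to the identity through $f\,dx\mapsto\int(f-\bar f)\,dx$, where $\bar f$ is the mean of $f$ on the current edge and the integral starts at its left end. Applying this in each variable gives $\alpha-WI\alpha=d\gamma$, with $|\gamma|\lesssim\ep\sup|\alpha|$ on each lattice cube. Thus $\beta:=Wa+\gamma$ is a primitive of $\alpha$ on $Q$, and $|\beta|\lessapprox\mu\|\omega\|$.

It remains to make the construction linear. Set $v:=\mu^{-1}J^{-1/2}$. By (\ref{eq_logs}), $\|v\beta\|_{L^2(Q)}\lessapprox\|\omega\|$. The primitive $\beta_0$ of $\alpha$ that minimizes this Hilbert norm is linear in $\omega$. Lemma \ref{lem_smooth} (i), with $q=2$, gives $|\mathcal S\beta_0|\lessapprox\mu\|\omega\|$. As $(w\mu)^p=J^{-1}$, (\ref{eq_logs}) shows that $\|\mathcal S\beta_0\|\lessapprox\|\omega\|$. Since $d\mathcal S\beta_0=\mathcal S\mathcal S\omega$, the form $\mathcal S\beta_0+\mathcal K\mathcal S\omega+\mathcal K\omega$ is the desired primitive.
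\end{proof}

\subsection{Proof of Theorem \ref{thm_poincare}}
\setcounter{ste}{0}
We argue by induction on $n$, the case $n=0$ being trivial. It suffices to prove that
\begin{equation}\label{eq_goal}
\poi(\bou_1,\bou_C)\lesssim T^{C\delta},
\end{equation}
with $C$ independent of $\delta$. Indeed, this estimate applies to the rescalings of $w$, and Lemma \ref{lem_glue} then gives the theorem, since $\delta$ is arbitrary. By Proposition \ref{pro_polylog}, we may assume that $T$ is large. We work in the coordinates of an adapted grid, fix a radius $r$, and set
$$\Sigma_r(a,b):=\{x\in\bou_r:a<\rho(x)<b\}.$$

\begin{ste}\label{ste_thin}
For each constant $K$ and all $\sigma\le1$,
$$\poi\big(\Sigma_r(\sigma/K,K\sigma),\ \Sigma_{r+1}(\sigma/2K,2K\sigma)\big)\lesssim\sigma T^\delta.$$
\end{ste}
\begin{proof}
Rescale by $1/\sigma$. By Lemma \ref{lem_chart}, each point of the larger set has a neighborhood of fixed size which is bi-Lipschitz equivalent to the product of a ball of $\R^{n-1}$ with an interval, the weight being equivalent to a function of the first factor. On such a product, let $\bar\omega$ be the average of the restrictions of a closed form $\omega$ to the horizontal slices. Integrating along the interval and averaging over the starting point gives $\omega=\bar\omega+d\eta$, where $\bar\omega$ is closed and both $\bar\omega$ and $\eta$ have norm $\lesssim\|\omega\|$. The induction hypothesis applies to $\bar\omega$. Thus the hypothesis of Lemma \ref{lem_glue} holds with $\Lambda=T^{\delta'}$ for every $\delta'>0$, with $C_0$ and $s_0$ independent of $\delta'$. By (\ref{eq_rho}), the smaller set is covered by boundedly many unit balls, and we conclude by taking $\delta'$ small.
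\end{proof}

\begin{ste}\label{ste_long}
If $(a,b)$ is free, then $\poi(\Sigma_r(a,b),\bou_{r+C})\lesssim(b/a)^CT^\delta$, with $C$ independent of $\delta$.
\end{ste}
\begin{proof}
Let $\phi$ be the isotopy of Lemma \ref{lem_push}. By step \ref{ste_thin}, $\omega$ has a primitive $\eta$ of norm $\lesssim T^\delta\|\omega\|$ on $\phi_1(\Sigma_r(a,b))$. By (\ref{eq_homotopy}), $\phi_1^*\eta+\mathcal K\omega$ is a primitive on $\Sigma_r(a,b)$ with the required bound.
\end{proof}

\begin{ste}\label{ste_core}
There is a constant $A>0$ such that $\poi(\Sigma_r(0,4\sigma),\bou_{r+1})\lesssim\sigma T^A$ for all $\sigma\le1$.
\end{ste}
\begin{proof}
Rescale by $1/\sigma$, and combine (\ref{eq_rho}), Proposition \ref{pro_polylog}, and Lemma \ref{lem_glue}.
\end{proof}

\begin{ste}
We prove (\ref{eq_goal}).
\end{ste}
\begin{proof}
Set $\sigma_0:=1$. Let $\sigma_{l+1}$ be the least $\sigma\in[\sigma_lT^{-\delta},\sigma_l/16]$ such that $(\sigma/4,4\sigma_l)$ is free, or $\sigma_l/16$ if there is none. Stop at the first $q$ such that $\sigma_q\le T^{-A}$. As $T$ is large, $T^{-A-\delta}>4K_0\ep$. Therefore, for each $l<q$, either $\sigma_{l+1}=\sigma_lT^{-\delta}$, or $\sigma_{l+1}$ is equivalent to $1$ or to an edge length. There are boundedly many edge lengths, and $\sigma_{l+1}\le\sigma_l/16$. Hence {\it $q$ is bounded}.

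Let $\omega$ be closed on $\bou_{r+C}$. Steps \ref{ste_thin} and \ref{ste_long} give, for each $l<q$, a primitive $\eta_l$ on $\Sigma_r(\sigma_{l+1}/4,4\sigma_l)$. Step \ref{ste_core} gives a primitive $\eta_q$ on $\Sigma_r(0,4\sigma_q)$. All have norm $\lesssim T^{C\delta}\|\omega\|$.

For $1\le l\le q$, the form $\eta_{l-1}-\eta_l$ is closed on $\Sigma_r(\sigma_l/4,4\sigma_l)$. By step \ref{ste_thin}, it equals $d\theta_l$ on $\Sigma_{r-1}(\sigma_l/2,2\sigma_l)$, with $\|\theta_l\|\lesssim\sigma_lT^{C\delta}\|\omega\|$. Let $\chi$ be a smooth function equal to $0$ on $(-\infty,2/3]$ and to $1$ on $[3/2,\infty)$. On the pairwise disjoint sets $\Sigma_{r-1}(\sigma_l/2,2\sigma_l)$, the forms
$$\eta_l+d\big(\chi(\rho/\sigma_l)\,\theta_l\big)$$
interpolate between $\eta_l$ and $\eta_{l-1}$. We obtain a primitive of $\omega$ on $\bou_{r-1}$ of norm $\lesssim T^{C\delta}\|\omega\|$. For $r$ large, this is (\ref{eq_goal}) in the original coordinates.
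\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{thm_annuli}}
We may assume that $M$ is unbounded. We start with a crude estimate.

The Lipschitz conic structure theorem \cite[Theorem 3.4.1]{livre} provides, for a subanalytic germ, a subanalytic homeomorphism with the cone over its link, which preserves the distance to the vertex and is bi-Lipschitz away from it. Apply it to the closure of the image of $M$ under the inversion $x\mapsto x/|x|^2$. We get a compact manifold $L$ and, for $R$ large, a definable family of bi-Lipschitz homeomorphisms $L\times(1,8)\to A'_R$. Their constants, like the supremum of $w+1/w$ on $A_R'$, are definable functions of $R$. They are thus bounded by a power of $R$. On $L\times(1,8)$, there is a bounded linear operator assigning a primitive to each exact $L^p$ form: average over the interval as in step \ref{ste_thin} above, and use the $L^p$ Hodge decomposition of $L$ \cite{scott}. Hence each exact form $\omega$ on $A'_R$ has a primitive $\theta$, linear in $\omega$, such that
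\begin{equation}\label{eq_crude}
\|\theta\|_{A'_R}\le R^{C}\|\omega\|_{A'_R}.
\end{equation}

Rescale by $1/R$, and set $M_R:=R^{-1}M$, $w_R(x):=w(Rx)$. We keep the names $\omega$ and $\theta$ for the rescaled forms. By polynomial boundedness, there is $\nu$ such that for $R$ large the number $t:=R^{-\nu}$ has the following properties in $\bou_{10}$:
\begin{enumerate}[(i)]
\item Each point within $4t$ of $M_R$ has a unique nearest point $\pi(x)\in M_R$.
\item $t\le w_R\le1/t$, and $w_R(x)\le2w_R(y)$ if $|x-y|\le t$.
\end{enumerate}
By (i), in $\bou_9$ the second fundamental form of $M_R$ is $\lesssim1/t$, and on the $t$-neighborhood of $M_R$ the retraction $\pi$ has bounded derivative and normal jacobian $\sim1$.

Let $\ep:=R^{-\nu'}$, with $\nu'>\nu$ to be chosen. Define
$$\tilde w(x):=w_R(x)\,\big(1+d(x,M_R)/\ep\big)^{-n-1}$$
on $\overline\bou_8$, and extend it to $\R^n$ by composing with the radial retraction onto this ball. This function is a weight, with constants that only depend on $n$. Regarding $R$ and $\ep$ as independent parameters, we see that it belongs to a definable family that only depends on the family containing $(M,w)$, and not on $\nu$ or $\nu'$.

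On $\{3/2<|x|<7\}$, consider the closed form $\tilde\omega:=d(\chi\,\pi^*\theta)$. Here $\chi$ is a function of $d(x,M_R)$, equal to $1$ below $t/2$ and to $0$ above $t$, with $|d\chi|\lesssim1/t$. Where $d(x,M_R)<t/2$, we have $\tilde\omega=\pi^*\omega$. Integrating along the fibers of $\pi$, and using (\ref{eq_crude}) on the remaining part, we get
$$\|\tilde w\tilde\omega\|_{L^p}\lesssim\big(\ep^{(n-m)/p}+\ep^{n+1}R^{C'}\big)\|\omega\|,$$
with $C'$ independent of $\nu'$. We fix $\nu'$ so large that the first term dominates. Then $T=\nu'\log R$.

By Theorem \ref{thm_poincare}, if $\omega$ satisfies $N$ linear conditions, then $\tilde\omega$ has a primitive $\tilde\eta$ on $\{2<|x|<5\}$, linear in $\omega$, such that
$$\|\tilde w\tilde\eta\|_{L^p}\lesssim T^\delta\ep^{(n-m)/p}\|\omega\|.$$
The number $N$ only depends on $p$, $\delta$, and the family.

To come back to $M_R$, fix a Thom form supported in the unit disc bundle of the tautological bundle over the Grassmannian of oriented $(n-m)$-planes. Pull it back by the mapping that sends $x$ to the normal space at $\pi(x)$, together with the vector $(x-\pi(x))/\ep$. As this mapping has derivative $\lesssim1/\ep$, we get a Thom form $\Xi$ of $M_R$, supported in its $\ep$-neighborhood, with $|\Xi|\lesssim\ep^{m-n}$. The fiber integral $\eta:=\pi_*(\tilde\eta\wedge\Xi)$ satisfies $d\eta=\omega$ on $R^{-1}A_R$. By H\"older's inequality,
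$$\|\eta\|\lesssim\ep^{(m-n)/p}\|\tilde w\tilde\eta\|_{L^p}\lesssim T^\delta\|\omega\|.$$
Undoing the rescaling gives the factor $R$. \qed

\subsection{Proof of Theorem \ref{thm_main}}
The case $k=0$ is clear, so let $k\ge1$. Let $N$ be given by Theorem \ref{thm_annuli} for $\delta=1/p$. Let $b$ bound all the Betti numbers of $M$ and of the $A_R$. By Hardt's triviality theorem, $b$ is uniform in families. We show that every finite dimensional subspace $V\subset Z^k_p(M,w)$ with $\dim V>N+2b$ contains a nonzero element of $\overline E{}^k_p(M,w)$. This will give $\dim\overline H{}^k_p(M,w)\le N+2b$.

Locally $L^p$ forms compute de Rham cohomology. Replacing $V$ with a subspace of dimension $>N+b$, we may thus assume that each $\omega\in V$ has a locally $L^p$ primitive $\theta$ on $M$, linear in $\omega$. Put
$$a(R):=\sup\{\|\omega\|_{A'_R}:\ \omega\in V,\ \|\omega\|_M=1\}.$$
As $V$ is finite dimensional, $\sum_la(2^l)^p<\infty$. Hence $(\log R)^{1/p}a(R)$ tends to $0$ along a sequence $R\to\infty$.

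Fix a large $R$ in this sequence. On a subspace of $V$ of dimension $>b$, Theorem \ref{thm_annuli} gives a primitive $\eta$ on $A_R$. The class of the closed form $\theta-\eta$ in $H^{k-1}(A_R)$ is linear in $\omega$. Therefore there is $\omega_R\in V$, with $\|\omega_R\|_M=1$, for which $\theta-\eta=d\zeta$ on $A_R$, with $\zeta$ locally $L^p$.

Take smooth functions $\chi_1,\chi_2$ of $|x|/R$, valued in $[0,1]$, such that $\chi_1$ passes from $0$ to $1$ on $[3.1,3.4]$ and $\chi_2$ from $1$ to $0$ on $[3.6,3.9]$. The form $\theta_R:=\chi_2\,(\theta-d(\chi_1\zeta))$ is $L^p$ and compactly supported, and
$$d\theta_R=\chi_2\,\omega_R+d\chi_2\wedge\eta.$$
By mollification, $d\theta_R\in\overline E{}^k_p(M,w)$. Moreover,
$$\|\omega_R-d\theta_R\|_M\le\|\omega_R\|_{M\setminus\bou_R}+C(\log R)^{1/p}a(R),$$
which tends to $0$ along our sequence. A subsequence of the $\omega_R$ converges to a unit vector of $V$, which thus belongs to $\overline E{}^k_p(M,w)$. \qed

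\section{Further remarks}

\begin{rems}\label{rems}
\leavevmode
\begin{enumerate}
\item {\it Conformal changes.} Let $f$ be a positive continuous globally subanalytic function on $\R^n$, smooth on $M$. Multiplying the metric by $f^2$ amounts, in degree $k$, to using the weight $f^{m/p-k}$. By Corollary \ref{cor_hodge}, the closed and coclosed $L^2$ forms of every such metric, complete or not, form a finite dimensional space.

\item {\it Classical ends.} Let $\phi:L\to Y$ be an analytic fibration between compact analytic submanifolds of Euclidean spaces, with $Y$ contained in the unit sphere. The metric of the globally subanalytic end $\{(r\phi(y),y):r\ge1,\ y\in L\}$ is equivalent to $dr^2+r^2\phi^*g_Y+g_L$. This gives the cylindrical, conical, and fibred boundary ends, and (1) gives the fibred cusps. For these ends, \cite{aps,hhm} compute the dimension, which we do not.

\item {\it The dimension is not topological.} Let $M$ be the graph of the quadratic Hopf mapping $Q:\R^4\to\R^3$, for which $|Q(z)|=|z|^2$. Let $\vartheta$ be the radial pull-back of the standard contact form of the unit sphere. Set $\omega:=d(\chi\vartheta)$, where $\chi=0$ near the origin and $\chi=1$ near infinity. Near infinity, $\omega$ is a multiple of the pull-back of the area form by $Q/|Q|$, so that $|\omega|\le C|z|^{-4}$ on $M$. The volume element of $M$ is at most $C(1+|z|)^3dz$. Hence $\omega\in Z^2_2(M,1)$. By Stokes' formula, $\int_M\omega\wedge\omega=\int_{|z|=1}\vartheta\wedge d\vartheta\ne0$. Thus $M$ carries a nonzero $L^2$ harmonic $2$-form, although it is algebraically isomorphic to $\R^4$, which carries none.

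\item {\it The embedding matters.} The hyperbolic metric of the disc is complete and semialgebraic, and has infinitely many independent $L^2$ harmonic $1$-forms. Theorem \ref{thm_main} therefore does not extend to all complete semialgebraic Riemannian metrics.
\end{enumerate}
\end{rems}

\begin{thebibliography}{99}

\bibitem{aps} M. Atiyah, V. Patodi, I. Singer, Spectral asymmetry and Riemannian geometry I, Math. Proc. Cambridge Philos. Soc. 77 (1975).

\bibitem{carsob} G. Carron, $L^2$-cohomologie et in\'egalit\'es de Sobolev, Math. Ann. 314 (1999).

\bibitem{carflat} G. Carron, $L^2$-cohomology of manifolds with flat ends, Geom. Funct. Anal. 13 (2003).

\bibitem{carnotes} G. Carron, $L^2$ harmonic forms on non compact manifolds, arXiv:0704.3194.

\bibitem{cheeger} J. Cheeger, On the Hodge theory of Riemannian pseudomanifolds, Proc. Sympos. Pure Math. 36 (1980).

\bibitem{cm} T. Colding, W. Minicozzi, Harmonic functions on manifolds, Ann. of Math. 146 (1997).

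\bibitem{dk} D. D'Acunto, K. Kurdyka, Bounds for gradient trajectories and geodesic diameter of real algebraic sets, Bull. London Math. Soc. 38 (2006).

\bibitem{dph} T. De Pauw, R. Hardt, Linear isoperimetric inequality for normal and integral currents in compact subanalytic sets, arXiv:2012.02667.

\bibitem{vdd} L. van den Dries, Tame topology and o-minimal structures, Cambridge University Press, 1998.

\bibitem{vdds} L. van den Dries, P. Speissegger, O-minimal preparation theorems, in Model theory and applications, Quad. Mat. 11 (2002).

\bibitem{gromov} M. Gromov, Spectral geometry of semi-algebraic sets, Ann. Inst. Fourier 42 (1992), 249--274.

\bibitem{hardt} R. Hardt, Topological properties of subanalytic sets, Trans. Amer. Math. Soc. 211 (1975).

\bibitem{hhm} T. Hausel, E. Hunsicker, R. Mazzeo, Hodge cohomology of gravitational instantons, Duke Math. J. 122 (2004).

\bibitem{kleiner} B. Kleiner, A new proof of Gromov's theorem on groups of polynomial growth, J. Amer. Math. Soc. 23 (2010).

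\bibitem{kr} C. Kottke, F. Rochon, $L^2$-cohomology of quasi-fibered boundary metrics, arXiv:2103.16655.

\bibitem{lott} J. Lott, $L^2$-cohomology of geometrically infinite hyperbolic $3$-manifolds, Geom. Funct. Anal. 7 (1997).

\bibitem{miller} C. Miller, Expansions of the real field with power functions, Ann. Pure Appl. Logic 68 (1994).

\bibitem{scott} C. Scott, $L^p$ theory of differential forms on manifolds, Trans. Amer. Math. Soc. 347 (1995).

\bibitem{vlt} G. Valette, Lipschitz triangulations, Illinois J. Math. 49 (2005), 953--979.

\bibitem{vvan} G. Valette, Vanishing homology, Selecta Math. 16 (2010).

\bibitem{vreg} G. Valette, Regular vectors and bi-Lipschitz trivial stratifications in o-minimal structures, in Handbook of Geometry and Topology of Singularities IV, Springer, 2023; arXiv:2110.05759.

\bibitem{source} G. Valette, $L^p$ Hodge theory for bounded subanalytic manifolds, arXiv:2405.17215.

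\bibitem{livre} G. Valette, On subanalytic geometry, arXiv:2507.23622.

\end{thebibliography}
\end{document}
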